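# The bead process with arbitrary weights and a characterization of $\operatorname{Sine}_\beta$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bead process of Najnudel and Virág is a Markov chain on point configurations, driven by independent gamma weights, which preserves the $\operatorname{Sine}_\beta$ process. We study the same chain for arbitrary positive i.i.d. weights of mean $1$ and finite variance $\sigma^2$, where no exact formula is available. We show that it has a unique translation-invariant equilibrium of density one, which attracts every stationary simple point process of that density. The equilibrium has the logarithmic number variance and the Gaussian free field fluctuations of a beta ensemble with $\beta=2/\sigma^2$. If the weights are non-constant and have all moments, a point process which is preserved at two different values of the coupling constant must be $\operatorname{Sine}_\beta$, and the weights must be gamma variables.

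## 1. Introduction

In [NV], Najnudel and Virág associate a Markov chain to each square-integrable law $\nu$ on $(0,\infty)$ and each real number $h$. Given points $(\lambda_j)_{j\in\mathbb Z}$ on the line, one draws independent weights $\gamma_j$ of law $\nu$, and the next configuration is the set of solutions of

$$\sum_{j\in\mathbb Z}\frac{\gamma_j}{\lambda_j-z}=h. \tag{1}$$

This equation describes the effect on a spectrum of a rank one perturbation whose vector has squared coordinates $\gamma_j$ in the eigenbasis. The level $h$ encodes the coupling constant. Consecutive configurations interlace.

If $\nu$ is a gamma law of shape $\beta/2$, it is proven in [NV] that $\operatorname{Sine}_\beta$ is invariant for every $h$. The stationary chain generalizes the bead process of Boutillier [Bou]. It is the bulk limit of the Hermite $\beta$ corners [NV], and of the minors of Wigner matrices (Huang [H]). The invariance comes from an exact computation of Killip and Nenciu [KN], which is specific to gamma weights. This leaves three questions:

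- Does the chain have an equilibrium for other weights, and does it converge to it?
- Which features of random matrix spectra survive?
- What singles out the gamma weights and the $\operatorname{Sine}_\beta$ process?

The goal of this paper is to answer them. We normalize the density of points and the mean of $\nu$ to be $1$, we denote by $\sigma^2$ the variance of $\nu$, and we set $\beta=2/\sigma^2$.

**Equilibrium** (Theorem 10). For all $\nu$ and $h$, there is exactly one translation-invariant law $\mathbb Q_{\nu,h}$ of density one preserved by the chain. The chain converges to it from every stationary simple point process of density one, with no assumption on moments or correlations. The sequence of its gaps is a factor of an i.i.d. sequence.

**Universality at large scales** (Theorem 13). The number of points in an interval of length $R$ has variance equivalent to $\frac{2}{\beta\pi^2}\log R$. The fluctuations of the stationary chain, seen as a random surface, converge to the Gaussian free field. The limit depends on $\nu$ only through $\beta$.

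**Characterization** (Theorem 15). Suppose that $\nu$ has all moments and $\sigma>0$. If one stationary point process of density one is preserved at two different levels, then $\nu$ is a gamma law and the process is $\operatorname{Sine}_\beta$. For any other such $\nu$, none of the laws $\mathbb Q_{\nu,h}$ is a $\operatorname{Sine}$ process.

The hypothesis of the characterization mentions no density, no logarithmic interaction and no Gaussian variable. Independence and invariance alone force both the Porter–Thomas law of the weights and the Wigner–Dyson statistics of the points. The other characterizations of $\operatorname{Sine}_\beta$ known to us start from the log-gas. They use its free energy (Erbar, Huesmann and Leblé [EHL]), its DLR equations (Assiotis [A]) or, for rational $\beta$, its loop equations (Bourgade and Huang [BH]).

Earlier results on the iteration of (1) concern gamma or constant weights. For constant weights and $h=0$, the chain is the differentiation of an entire function, and Pemantle and Subramanian [PS] proved convergence to a lattice from a Poisson process. Galligo and Najnudel [GN] studied the macroscopic evolution for polynomials. For beta ensembles, the optimal local law is due to Bourgade, Mody and Pain [BMP]. Gaussian fluctuations of $\operatorname{Sine}_\beta$ and of corners processes are proven in Leblé [L], Borodin and Gorin [BG] and Gorin and Huang [GH]. These works on beta ensembles rely on an explicit density, which we do not have.

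Our factor property also applies to $\operatorname{Sine}_\beta$. There it complements the recent results on decorrelation and tail triviality of Dumaz and Malvy [DM] and Assiotis and Suzuki [AS]; see Osada [Os] for the determinantal case.

We obtain no formula for the correlation functions of $\mathbb Q_{\nu,h}$, and we do not know whether the moment assumption in Theorem 15 is necessary. The characterization of bead processes by their Gibbs property, also raised in [NV], is not treated here.

The paper is organized as follows.

In Section 2, we define the chain for every stationary point process and express it in terms of the Stieltjes transform.

In Section 3, we prove the main estimate, which shows that the chain creates optimal rigidity from any stationary initial condition. It is a version of the method of characteristics, used for Dyson Brownian motion by Huang and Landon [HL]. Here a subharmonic function replaces the individual characteristics, so that no a priori bound is needed.

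In Section 4, we show that the transition is continuous, and that it acts on the difference of two configurations through a doubly stochastic matrix.

In Section 5, we deduce existence, uniqueness and convergence. Coupling two copies through the same noise is an idea that we take from Funaki and Spohn [FS] and Bourgade, Erdős, Yau and Yin [BEYY]. A similar fixed point problem for queues is treated by Mairesse and Prabhakar [MP].

In Section 6, we obtain $\mathbb Q_{\nu,h}$ as the scaling limit of the equilibria of random reflection chains on the unitary group.

Section 7 contains the convergence to the Gaussian free field, and Section 8 the characterization of $\operatorname{Sine}_\beta$.

## 2. Stieltjes transform for stationary point processes

We fix $\nu$ and $h$ as above, and set

$$c=\frac1{h-i\pi},\qquad v=\Im c=\pi|c|^2 .$$

Points of the upper half-plane $\mathbb H$ are written $z=x+i\eta$. A holomorphic map $F:\mathbb H\to\mathbb H$ is called a Herglotz function. It satisfies $|F'(z)|\le\Im F(z)/\eta$, and $\eta\,\Im F(i\eta)$ is nondecreasing. The notation $\lesssim$ hides constants which may depend on $\nu$, $h$, and the orders of the moments and derivatives involved.

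Series over $j\in\mathbb Z$ are limits of the sums over $|j|\le n$. A *configuration* is a nondecreasing sequence $\lambda=(\lambda_j)_{j\in\mathbb Z}$ such that $\lambda_j/j\to1$ as $|j|\to\infty$ and such that

$$s(z)=\sum_j\frac1{\lambda_j-z}$$

converges. When the labels play no role, we identify $\lambda$ with the point measure $N=\sum_j\delta_{\lambda_j}$.

**Lemma 1.** *Suppose that $\lambda_j/j\to1$, that the Cesàro means of $a_j>0$ tend to $1$ in both directions, and that $\sum_j a_j/(\lambda_j-z)$ converges for one $z\in\mathbb H$. Then the series converges locally uniformly off the points $\lambda_j$, and its value at $i\eta$ tends to $i\pi$ as $\eta\to\infty$.*

*Proof.* The terms for two values of $z$ differ by $O(a_j/j^2)$, and $\sum_{|j|>n}a_j/j^2=O(1/n)$. This gives the first claim.

At $z=i\eta$, the sum over $|j|\le K\eta$ tends to $\int_{-K}^K dx/(x-i)$. The remaining sum equals $\sum_{|j|>K\eta}a_j/\lambda_j+O(1/K)$, and the first term is the tail of a convergent series. Let $\eta\to\infty$ and then $K\to\infty$. $\square$

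Let $\mathcal P$ be the set of translation-invariant laws of point measures, with multiple points allowed, whose asymptotic density is almost surely $1$. By the ergodic theorem, their intensity is $1$. Cotlar's theorem [C] states that $\sum_{0<|m|\le n}X_m/m$ converges almost surely for every stationary integrable sequence $(X_m)$. Applied to $X_m=N([m,m+1))$, it shows that every law in $\mathcal P$ is carried by configurations.

Given a configuration $\lambda$ and independent weights $\gamma_j$ of law $\nu$, set

$$W(z)=\sum_j\frac{\gamma_j-1}{\lambda_j-z},\qquad S=s+W .$$

The series converges almost surely, and

$$\mathbb E[W\mid\lambda]=0,\qquad \mathbb E[|W|^2\mid\lambda]=\sigma^2\frac{\Im s}{\eta},\qquad \mathbb E[|W'|^2\mid\lambda]\le\sigma^2\frac{\Im s}{\eta^3}. \tag{2}$$

If $\lambda_j<\lambda_{j+1}$, let $\mu_j$ be the unique solution of $S=h$ in $(\lambda_j,\lambda_{j+1})$. Otherwise, let $\mu_j=\lambda_j$. By interlacing, $\mu$ is a configuration. We denote its Stieltjes transform by $s^+$, and the transition $\lambda\mapsto\mu$ by $T$. It maps $\mathcal P$ to itself. The normalization of [NV] is recovered by multiplying the points by $2\pi$ and the weights by $2$, and dividing $h$ by $\pi$.

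**Lemma 2.** *One has $s^+=s+\delta$, where $\delta=S'/(h-S)$. Moreover, $|\delta(z)|\le1/\eta$.*

*Proof.* The imaginary part of $\log(S-h)$ lies in $(0,\pi)$. Its boundary value is $\pi$ on the intervals $(\lambda_j,\mu_j)$ and $0$ almost everywhere else. Differentiating the Herglotz representation gives

$$\frac{S'(z)}{S(z)-h}=\sum_j\int_{\lambda_j}^{\mu_j}\frac{dy}{(y-z)^2}=s(z)-s^+(z).$$

Finally, $|\delta|\le|S'|/\Im S\le1/\eta$. $\square$

We measure the distance between $s$ and its limit at infinity by

$$u=s-i\pi,\qquad b=\frac{s-i\pi}{s+i\pi}.$$

The function $b$ takes values in the unit disc. We also set $V(w)=\Im\frac1{h-w}=\frac{\Im w}{|h-w|^2}$ for $w\in\mathbb H$. The next lemma is the mean value principle behind the Cauchy laws of Aizenman and Warzel [AW]; see also [NN].

**Lemma 3.** *Under any law in $\mathcal P$, one has $\mathbb E[b(z)^m]=0$ for $m\ge1$, and $\mathbb E[V(s(z))]\le v$.*

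*Proof.* If $f$ is bounded and harmonic on $\mathbb H$, then $\mathbb E f(s(z))$ is bounded, harmonic and independent of $x$. It is therefore constant, and equal to $f(i\pi)$ by Lemma 1. This gives the first claim. For the second, take $f=V(\cdot+i\varepsilon)$ and use Fatou's lemma. $\square$

## 3. Rigidity created by the Markov chain

Fix an even integer $p\ge2$. Let $\psi$ be a smooth radial subharmonic function on $\mathbb C$, equal to $|\zeta|^p$ for $|\zeta|\le1/4$ and harmonic for $|\zeta|\ge1/2$. It is obtained by multiplying the Laplacian of $|\zeta|^p$ by a radial cutoff, and it is comparable to $|\zeta|^p$ on the unit disc. For a law in $\mathcal P$, define

$$\varphi(w)=\psi\Big(\frac{w-i\pi}{w+i\pi}\Big),\qquad a(\eta)=\mathbb E\,\varphi(s(i\eta)).$$

Then $a(\eta)$ is comparable to $\|b(i\eta)\|_p^p$, and tends to $0$ at infinity. By translation invariance,

$$a''(\eta)=\mathbb E\big[\Delta\varphi(s)\,|s'|^2\big]\ge0. \tag{3}$$

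Hence $a$ is convex and nonincreasing. Let $a^+$ be the same function after one step of the chain.

**Proposition 4.** *There is a constant $C$, depending only on $p$ and $\sigma$, such that for every law in $\mathcal P$ and every $\eta\ge1$,*

$$a^+(\eta)\le a\Big(\eta+\frac v3\Big)+\frac{Cv}{\eta^2}\Big(a(\eta/2)^{1/p}+\frac1\eta\Big)^{p-1}.$$

*Proof.* In this proof, the implicit constants depend only on $p$ and $\sigma$. Set $A=a(\eta/2)^{1/p}$. The monotonicity of $a$ and Cauchy's formula give $\|b(i\eta)\|_p\lesssim A$ and $\|b'(i\eta)\|_p\lesssim A/\eta$. Write

$$\mathbb E[\delta\mid\lambda]=\frac{s'}{h-s}+e,\qquad \varphi(s+\delta)=\varphi(s)+2\Re\big(\partial\varphi(s)\,\delta\big)+\mathcal R,$$

where $\partial$ is the holomorphic derivative. We estimate the three resulting contributions to $a^+-a$.

*The transport term.* Let $Z=2\,\partial\varphi(s)\,s'/(h-s)$. Then $|Z|\lesssim1/\eta$, and

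$$\bar\partial_zZ=\frac12\,\frac{\Delta\varphi(s)|s'|^2}{h-s}.$$

Since $\mathbb EZ$ depends only on $\eta$, we get $\frac d{d\eta}\Re\,\mathbb EZ=\mathbb E[\Delta\varphi(s)|s'|^2V(s)]$. On the support of $\Delta\varphi$ one has $|b|\le1/2$, and then $v/3\le V(s)\le3v$ by Harnack's inequality. Using (3),

$$\Re\,\mathbb EZ(i\eta)\le-\frac v3\int_\eta^\infty a''=\frac v3a'(\eta)\le a\Big(\eta+\frac v3\Big)-a(\eta).$$

*The term $e$.* We have $|e|=|\nabla m|$, where $m=\mathbb E[\arg(S-h)\mid\lambda]-\arg(s-h)$ is harmonic in $z$. The principal argument satisfies $|\arg(1+X)-\Im X|\lesssim|X|^2$ for all $X\neq-1$. Taking $X=W/(s-h)$ and using (2), we find $|m|\lesssim V(s)/\eta$. The gradient estimate for harmonic functions, and Harnack's inequality for $V\circ s$, give $|e|\lesssim V(s)/\eta^2$.

We now show that for $l=p-1$,

$$\mathbb E\big[|b|^{l}V(s)\big]\lesssim v\,\mathbb E|b|^{l}. \tag{4}$$

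On the event $|b|\le1/2$, this follows from $V(s)\le3v$. For the complementary event, note that $V(s)/v=\Re\frac{1+\omega b}{1-\omega b}$ for some constant $\omega$ of modulus one. Let

$$U=\frac{V(s)}v-1-2\Re\sum_{j=1}^{l-1}(\omega b)^j .$$

Then $V(s)/v\le U+2l$, and $|U|\le4|b|^l$ when $|b|\le1/2$. Moreover, $\mathbb EU\le0$ by Lemma 3. Hence

$$\mathbb E\big[V(s)/v\,;\,|b|>\tfrac12\big]\le-\mathbb E\big[U\,;\,|b|\le\tfrac12\big]+2l\,\mathbb P\big[|b|>\tfrac12\big]\lesssim\mathbb E|b|^l,$$

which proves (4). Since $|\partial\varphi(s)|\lesssim|b|^{p-1}$, the contribution of $e$ is $\lesssim v\eta^{-2}A^{p-1}$.

*The remainder.* Since $|\delta|\le1/\eta\le1$, Taylor's formula gives

$$|\mathcal R|\lesssim(|b|+1/\eta)^{p-2}(1+|s|)^{-2}|\delta|^2 .$$

If $|c(S-i\pi)|\le1/2$, then $|\delta|\le2|c||S'|$. Otherwise, $|\delta|\le1/\eta\le2|c||S-i\pi|/\eta$. By (2),

$$\mathbb E[|\delta|^2\mid\lambda]\lesssim v\Big(|s'|^2+\frac{|u|^2}{\eta^2}+\frac{\Im s}{\eta^3}\Big).$$

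We have $|u|/(1+|s|)\lesssim|b|$. Separating the cases $|b|\le1/2$ and $|b|>1/2$, we also have $|s'|/(1+|s|)\lesssim|b'|+|b|/\eta$. Hölder's inequality and the bound $A\lesssim1$ give

$$\mathbb E|\mathcal R|\lesssim v\,(A+1/\eta)^{p-2}\big(A^2\eta^{-2}+\eta^{-3}\big)\lesssim v\eta^{-2}(A+1/\eta)^{p-1}.$$

Adding the three contributions proves the proposition. $\square$

**Theorem 5.** *Start the chain from any law in $\mathcal P$, and let $b_k$ be the function $b$ at time $k$. For all $p<\infty$ and $\eta\ge1$,*

$$\limsup_{k\to\infty}\|b_k(i\eta)\|_p\le C_{p,\sigma}/\eta .$$

*Proof.* We may take $p$ even. Let $a_k$ be the function $a$ at time $k$, and let $a^*=\limsup_k a_k$. Since $\varphi$ is bounded, iterating Proposition 4 gives $a_k(\eta)\le a_0(\eta+kv/3)+C/\eta$. Thus $a^*$ tends to $0$ at infinity.

The function $a^*$ is nonincreasing, and it satisfies the inequality of Proposition 4 with $a^*$ on both sides. Summing this inequality along $\eta+mv/3$, $m\ge0$, we get

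$$a^*(\eta)\le\frac C\eta\Big(a^*(\eta/2)^{1/p}+\frac1\eta\Big)^{p-1}.$$

Hence $M(\eta)=\eta\,a^*(\eta)^{1/p}$ satisfies $M(\eta)^p\le C(2M(\eta/2)+1)^{p-1}$ for $\eta\ge1$. Since $M$ is bounded on $[1/2,1]$, it is bounded on $[1,\infty)$. $\square$

We call a law in $\mathcal P$ *regular* if $\sup_{\eta\ge1}\eta\|b(i\eta)\|_p<\infty$ for all $p<\infty$.

**Lemma 6.** *Under a regular law, for all $p<\infty$, $r\ge0$, $\eta\ge1$ and $R\ge0$,*

$$\|u^{(r)}(z)\|_p\lesssim\eta^{-r-1},\qquad \|N((0,R])-R\|_p\lesssim\log(2+R),$$

*where the constants may depend on the law.*

*Proof.* If $\Im s(i\eta)\le2\pi$, then $|\Im u|\lesssim|b|$ at $i\eta$. If $\Im s(i\eta)>2\pi M$ with $M\ge1$, then $\Im s(iM\eta)>2\pi$, and so $|b(iM\eta)|>1/3$. This event has probability $\lesssim(M\eta)^{-q}$ for every $q$. It follows that $\|\Im u(z)\|_p\lesssim1/\eta$ for $\eta\ge1$. By the monotonicity of $\eta\,\Im s$, the same bound holds for all $\eta>0$.

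The derivatives of $u$ at $z$ are controlled by $\Im u$ on the circle of center $z$ and radius $\eta/2$. This gives the first claim for $r\ge1$. Integrating $u'$ from $i\infty$ gives it for $r=0$.

In particular, $N([0,1])\le2\Im s(i)$ has all moments, so we may assume $R\ge1$. We have

$$N((0,R])-R=\sum_jf(\lambda_j)+\frac1\pi\Im\int_0^Ru(x+i)\,dx,\qquad f(y)=\mathbf 1_{(0,R]}(y)-\frac1\pi\int_0^R\frac{dx}{(y-x)^2+1}.$$

The first term is $O(\log(2+R))$ in $L^p$, because $\sum_m\sup_{[m,m+1]}|f|\lesssim\log(2+R)$. For the second, deform the contour into the polygonal line through $i$, $iR$, $R+iR$ and $R+i$. $\square$

## 4. Properties of continuity and contraction

For $\mathbb Q\in\mathcal P$, the Palm measure $\mathbb Q^0$ is the law on configurations with $\lambda_0=0$ given by

$$\mathbb E^0F(\lambda)=\mathbb E\sum_j\chi(\lambda_j)\,F\big((\lambda_{j+i}-\lambda_j)_{i\in\mathbb Z}\big), \tag{5}$$

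where $\chi\ge0$ is any function of integral one. We use three standard facts.

- Under $\mathbb Q^0$, the gaps $\lambda_{j+1}-\lambda_j$ form a stationary sequence of mean one.
- The law of this sequence determines $\mathbb Q$.
- If $\mu$ is obtained in one step from $\lambda\sim\mathbb Q^0$, then $\mu-\mu_0$ has law $(\mathbb QT)^0$. Indeed, $\lambda_j\mapsto\mu_j$ is a bijection which commutes with translations.

We write $\mathbb Q_n\to\mathbb Q$ if $s$ converges in law for the locally uniform topology on $\mathbb H$. This implies convergence in law of the point measures for the vague topology.

**Lemma 7.** *If $\mathbb Q_n\in\mathcal P$ and $\lim_{\eta\to\infty}\limsup_n\mathbb E_n|b(i\eta)|^2=0$, then a subsequence converges to some $\mathbb Q\in\mathcal P$. Whenever $\mathbb Q_n\to\mathbb Q$ in $\mathcal P$, the pair $(\lambda,s)$ converges in law under the Palm measures, with the product topology on $\lambda$.*

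*Proof.* By Montel's theorem, $b$ converges in law along a subsequence. In the limit, $b(i\eta)\to0$ almost surely along some sequence $\eta\to\infty$. So the limit corresponds to a Herglotz function $s$, and $s(i\eta)\to i\pi$ along that sequence.

The representing measure of $s$ is a vague limit of point measures. It is thus a stationary point measure, of intensity at most one, and it has an asymptotic density $\varrho$. We have $\Im s(i\eta)=\alpha\eta+\pi\varrho+o(1)$, where $\alpha$ is the linear coefficient of $s$. This forces $\alpha=0$ and $\varrho=1$. The function $s$ then differs from the series of Section 2 by a real constant, which vanishes by Lemma 1.

For the last claim, use Skorokhod's representation, and label the points starting from the origin. The labelled sequences then converge almost surely. Take $\chi$ continuous with compact support in (5). The variables $\sum_j\chi(\lambda_j)$ converge almost surely and have mean one, as does their limit. They are therefore uniformly integrable, and we can pass to the limit in (5). $\square$

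**Lemma 8.** *Let $\lambda^{(n)}$ and $\lambda$ be configurations such that $\lambda^{(n)}_j\to\lambda_j$ for all $j$ and $s^{(n)}\to s$. If the same weights are used for all of them, then $(s^{(n)})^+\to s^+$ and $\mu^{(n)}_j\to\mu_j$ in probability. In particular, $\mathbb Q_n\to\mathbb Q$ implies $\mathbb Q_nT\to\mathbb QT$.*

*Proof.* The vectors $(1/(\lambda^{(n)}_j-z))_j$ converge coordinatewise. Their squared $\ell^2$ norms $\Im s^{(n)}(z)/\eta$ tend to the squared norm of the limit, so they converge in $\ell^2$. Thus $S^{(n)}(z)\to S(z)$ in probability. The convergence is locally uniform by Vitali's theorem, and Lemma 2 gives $(s^{(n)})^+\to s^+$. The convergence of each $\mu_j^{(n)}$ follows from vague convergence and interlacing. $\square$

**Lemma 9.** *Let $\lambda,\tilde\lambda$ be strictly increasing configurations and $d=\tilde\lambda-\lambda$. Let $\gamma$ be weights to which Lemma 1 applies with the points $\lambda$, and assume $\sum_j\gamma_j|d_j|/(1+j^2)<\infty$. For $\tau\in[0,1]$, let $S^\tau$ and $\mu^\tau$ be associated with $\lambda^\tau=\lambda+\tau d$ and $\gamma$. Then $\tilde\mu-\mu=Pd$, where*

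$$P_{ij}=\int_0^1\frac{w_i^\tau\,\gamma_j}{(\lambda_j^\tau-\mu_i^\tau)^2}\,d\tau,\qquad w_i^\tau=\frac1{(S^\tau)'(\mu_i^\tau)} .$$

*The matrix $P$ is doubly stochastic, with positive entries. Moreover, $\limsup_n\frac1{2n}\sum_{|i|\le n}w_i^\tau\le3v$.*

*Proof.* The assumption on $d$ shows that $S^\tau$ converges and can be differentiated term by term in $\tau$. The formula for $\tilde\mu-\mu$ follows from the implicit function theorem. The rows of $P$ sum to one by the definition of $w_i^\tau$.

We now drop $\tau$ from the notation. The Herglotz function $G=1/(h-S)$ has representing measure $\sum_iw_i\delta_{\mu_i}$. It has no linear term, since $G(i\eta)\to c$. Therefore

$$\sum_i\frac{w_i}{(\mu_i-\lambda_j)^2}=G'(\lambda_j)=\frac1{\gamma_j},$$

and the columns sum to one. Finally, $\frac1{5n}\sum_{|i|\le n}w_i\le\Im G(in)$ for large $n$, and the right-hand side tends to $v$. $\square$

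We will apply Lemma 9 when the two sequences of gaps, the weights and some real sequence $(f_j)$ are jointly stationary in $j$. Shifting the labels in each term, we get, for every $\Phi\ge0$,

$$\mathbb E\sum_jP_{0j}\Phi(f_j)=\mathbb E\Big[\Phi(f_0)\sum_iP_{i0}\Big]=\mathbb E\,\Phi(f_0). \tag{6}$$

In the same situation, the ergodic theorem gives $\mathbb Ew_0^\tau\le3v$.

## 5. The invariant measure for arbitrary weights

**Theorem 10.** *There is a unique law $\mathbb Q_{\nu,h}\in\mathcal P$ which is invariant under $T$. It has the following properties.*

1. *It is simple and regular.*
2. *For every simple $\mathbb Q_0\in\mathcal P$, one has $\mathbb Q_0T^k\to\mathbb Q_{\nu,h}$ as $k\to\infty$.*
3. *Under $\mathbb Q_{\nu,h}^0$, the sequence of gaps is a factor of an i.i.d. sequence.*

*Proof.* *Step 1: limit points.* Let $\mathbb Q_0\in\mathcal P$. By Theorem 5 and Lemma 7, the sequence $(\mathbb Q_0T^k)$ is relatively compact in $\mathcal P$, and its limit points are regular. By Lemma 8, for every $m$, each limit point $\mathbb Q$ can be written $\mathbb Q'T^m$ with $\mathbb Q'\in\mathcal P$.

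One step of the chain lowers each multiplicity by one and creates only simple points. The multiple points under $\mathbb Q$ therefore come from points of multiplicity at least $m+2$ under $\mathbb Q'$. Such sites have intensity at most $1/(m+2)$. Letting $m\to\infty$, we see that $\mathbb Q$ is simple. In particular, every invariant law in $\mathcal P$ is simple and regular.

*Step 2: limit points are invariant.* Suppose that $\mathbb Q_0$ is simple. Let $\lambda^0$ have law $\mathbb Q_0^0$, and let $\tilde\lambda^0$ be obtained from $\lambda^0$ in one step. From then on, run both chains with the same weights, and set $d^k=\tilde\lambda^k-\lambda^k$.

The sequence $d^k$ is stationary in $j$, and $d^0_0\in(0,\lambda^0_1)$ is integrable. By Lemma 9, Jensen's inequality and (6), $\mathbb E\,\Phi(d_0^k)$ is nonincreasing in $k$ for every convex $\Phi\ge0$. Taking $\Phi(y)=(|y|-M)_+$ shows that $(d^k_0)_{k\ge0}$ is uniformly integrable. We now fix $\Phi(y)=\sqrt{1+y^2}$ and set $\ell=\lim_k\mathbb E\,\Phi(d^k_0)$.

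Consider a subsequence along which $\mathbb Q_0T^k\to\mathbb Q$, and hence $\mathbb Q_0T^{k+1}\to\mathbb QT$. Translate both configurations by $-\lambda^k_0$. By Lemma 7, along a further subsequence they converge jointly in law, together with their Stieltjes transforms, to a pair $(\lambda,\tilde\lambda)$. The laws of $\lambda$ and $\tilde\lambda-\tilde\lambda_0$ are $\mathbb Q^0$ and $(\mathbb QT)^0$, which are simple by Step 1. The difference $d=\tilde\lambda-\lambda$ is jointly stationary with the gaps.

Apply one more step to this pair. Lemma 8, uniform integrability and (6) give

$$\mathbb E\,\Phi\Big(\sum_jP_{0j}d_j\Big)=\ell=\mathbb E\,\Phi(d_0)=\mathbb E\sum_jP_{0j}\Phi(d_j).$$

Since $\Phi$ is strictly convex and all $P_{0j}$ are positive, $d_j$ does not depend on $j$. The two configurations have the same gaps, so $\mathbb QT=\mathbb Q$. This proves existence. The convergence will follow from uniqueness.

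*Step 3: a stationary coupling.* Let $\mathbb Q,\tilde{\mathbb Q}\in\mathcal P$ be invariant. Each of them defines a stationary chain of gap sequences, indexed by $k\in\mathbb Z$ and driven by an i.i.d. array $(\gamma^k_j)$. Realize both chains with the same array, conditionally independently given this array. The joint law is invariant under shifts of $k$ and of $j$.

Put $\lambda^0_0=\tilde\lambda^0_0=0$. For $k\ge0$, let $d^k=\tilde\lambda^k-\lambda^k$, and let $P^k$ be the matrix of Lemma 9. We first prove two estimates: for $p<\infty$ and $r\ge1$,

$$\|d^k_j-d^k_0\|_p\lesssim\log(2+|j|),\qquad \mathbb E\sum_{|j|>r}P^k_{0j}\lesssim r^{-1/2}. \tag{7}$$

By (5) and Lemma 6,

$$\mathbb E^0|N((0,R])-R|^q\le\mathbb E\Big[N([0,1])\big(|N((0,R])-R|+N([0,1])+N([R,R+1])\big)^q\Big]\lesssim\log^q(2+R).$$

The same holds to the left of the origin. Hence $\mathbb Q^0[|\lambda_j-j|>t]\lesssim t^{-q}\log^q(2+|j|+t)$ for every $q$, and likewise for $\tilde{\mathbb Q}^0$. This gives the first estimate in (7), which also justifies the use of Lemma 9.

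It gives in addition that, outside an event of probability $O(1/r)$, one has $|\lambda^\tau_j-\mu^\tau_0|\ge|j|/2$ for all $\tau$ and all $|j|>r$. In that case,

$$\sum_{|j|>r}P_{0j}\le4\Gamma\int_0^1w_0^\tau\,d\tau,\qquad\text{where }\Gamma=\sum_{|j|>r}\frac{\gamma_j}{j^2}.$$

The left-hand side is always at most one, $\mathbb P[\Gamma>r^{-1/2}]\lesssim r^{-1/2}$, and $\mathbb Ew_0^\tau\le3v$. The second estimate in (7) follows.

*Step 4: uniqueness.* The sequence $d^k$ need not be stationary in $j$, so we subtract a slowly varying sequence from it. For an integer $L\ge4$, let

$$g_j=\frac1L\sum_{i=1}^Ld^0_{j+i},\qquad f^k=d^k-g .$$

Then $f^k$ is stationary in $j$. By (7),

$$\|f^0_0\|_2\lesssim\log L,\qquad\|g_{j+1}-g_j\|_2\lesssim\frac{\log L}L,\qquad\|g_j-g_0\|_p\lesssim\log(2+|j|).$$

We claim that there is a constant $C$ such that, for all $k\ge0$,

$$\mathbb E\sum_jP^k_{0j}(g_j-g_0)^2\le\varepsilon^2,\qquad\text{where }\varepsilon=CL^{-1/32}. \tag{8}$$

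The indices $|j|\le\sqrt L$ contribute at most $\mathbb E\max_{|j|\le\sqrt L}(g_j-g_0)^2\lesssim L^{-1}\log^2L$. A block $r<|j|\le2r$ contributes at most

$$\Big\|\sum_{|j|>r}P^k_{0j}\Big\|_2\,\Big\|\max_{|j|\le2r}|g_j-g_0|\Big\|_{32}^2\lesssim r^{-1/4}\,r^{1/16}\log^2r\lesssim r^{-1/8}.$$

Summing over $r=2^m\sqrt L$, $m\ge0$, gives (8).

Write $\|f\|=\|f_0\|_2$, and let $\operatorname{Var}_k$ be the variance with respect to the probability vector $(P^k_{0j})_j$. By (6),

$$\mathbb E\operatorname{Var}_k(f^k)=\|f^k\|^2-\|P^kf^k\|^2 .$$

Since $f^{k+1}=P^kf^k+(P^kg-g)$, the bound (8) gives $\|f^{k+1}\|\le\|P^kf^k\|+\varepsilon$. Hence $\|f^k\|\le\|f^0\|+k\varepsilon$, and

$$\mathbb E\operatorname{Var}_k(d^k)\le2\,\mathbb E\operatorname{Var}_k(f^k)+2\varepsilon^2\le2\|f^k\|^2-2\|f^{k+1}\|^2+4\varepsilon\|f^k\|+4\varepsilon^2 .$$

The left-hand side involves only the gaps and the weights at time $k$, so it depends neither on $k$ nor on $L$. Averaging over $0\le k<\lceil1/\varepsilon\rceil$ shows that it is $\lesssim\varepsilon\log^2L$. Letting $L\to\infty$, it vanishes. Thus $d^0$ is constant in $j$, the two sequences of gaps coincide, and $\mathbb Q=\tilde{\mathbb Q}$.

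We have also shown that two copies of the gap sequence, conditionally independent given the weights, are almost surely equal. The gap sequence is then a measurable function of the i.i.d. columns $(\gamma^k_j)_{k\in\mathbb Z}$, and this function commutes with the shift of $j$. $\square$

**Remark 11.** If $\nu$ is the gamma law of shape $\beta/2$ and mean one, then $\operatorname{Sine}_\beta$, rescaled to density one, is invariant for every $h$ by [NV, Section 6]. It is therefore equal to $\mathbb Q_{\nu,h}$. Nontrivial factors of Bernoulli shifts are Bernoulli (Ornstein [Or]), so the gap sequence of $\operatorname{Sine}_\beta$ is isomorphic to a Bernoulli shift for every $\beta>0$. If $\sigma=0$, then $\mathbb Q_{\nu,h}$ is the law of a uniform translate of $\mathbb Z$.

## 6. Convergence of random reflection chains

Consider configurations such that $\lambda_{j+n}=\lambda_j+n$, and $n$-periodic weights such that $\gamma_1,\dots,\gamma_n$ are independent with law $\nu$. Equation (1) becomes

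$$\sum_{j=1}^n\gamma_j\,k_n(\lambda_j-z)=h,\qquad k_n(w)=\frac\pi n\cot\frac{\pi w}n .$$

By [NV, Sections 2 and 5], it describes the eigenvalues $e^{2\pi i\lambda_j/n}$ of a unitary matrix after multiplication by a complex reflection. The squared coordinates of the reflection vector in the eigenbasis are proportional to the $\gamma_j$, and the angle is determined by $hn/\sum_{j=1}^n\gamma_j$.

This is a Feller chain on a compact space, and it commutes with rotations. It therefore has a rotation-invariant equilibrium, which plays the role of the circular beta ensemble.

**Theorem 12.** *For each $n$, let $\mathbb Q_n\in\mathcal P$ be an invariant law of the $n$-periodic chain. Then $\mathbb Q_n\to\mathbb Q_{\nu,h}$.*

*Proof.* A direct computation gives

$$|k_n(y-z)|^2\le\frac\pi n\coth\Big(\frac{\pi\eta}n\Big)\Im k_n(y-z)\le\Big(\frac1\eta+\frac\pi n\Big)\Im k_n(y-z),\qquad y\in\mathbb R. \tag{9}$$

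Fix $K\ge1$. By (9), Cauchy's formula and Harnack's inequality, the two second moment bounds in (2) hold for $\eta\le2Kn$, up to a factor depending on $K$. Lemma 2 is unchanged, and the weights enter the proof of Proposition 4 only through that lemma and (2).

Taking $p=2$ and using invariance, we get $a(\eta)\le a(Kn)+C_K/\eta$ for $\eta\ge1$. Moreover, $|u(iKn)|\lesssim e^{-2\pi K}$ for every periodic configuration. Since $K$ is arbitrary, Lemma 7 applies.

Let $\mathbb Q$ be a limit point of $(\mathbb Q_n)$, and use Skorokhod's representation. The vectors $(k_n(\lambda^{(n)}_j-z))_{-n/2<j\le n/2}$ converge coordinatewise to $(1/(\lambda_j-z))_j$. By (9), the upper limit of their norms is at most the norm of the limit, so they converge in $\ell^2$. The proof of Lemma 8 then gives $\mathbb QT=\mathbb Q$, and Theorem 10 identifies $\mathbb Q$. $\square$

## 7. Convergence towards the Gaussian free field

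Let $(\lambda^k)_{k\in\mathbb Z}$ be the stationary chain of point processes with marginal $\mathbb Q_{\nu,h}$. This is the bead process associated with $\nu$ and $h$. For a test function $f$ and $t\in\mathbb R$, set

$$X_R(t,f)=\sum_jf\big(\lambda_j^{\lfloor Rt\rfloor}/R\big)-R\int f .$$

It is the integral of $-f'$ against the centered counting function of the line $\lfloor Rt\rfloor$, in the variable rescaled by $R$.

**Theorem 13.** *As $R\to\infty$, the variables $X_R(t,f)$, for $t\in\mathbb R$ and real $f\in C_c^\infty(\mathbb R)$, converge in finite-dimensional distributions to a centered Gaussian family with covariance*

$$\mathbb E[X(t,f)X(t',g)]=-\frac1{\beta\pi^2}\iint f'(x)g'(y)\log\big|(x+ct)-(y+ct')\big|\,dx\,dy. \tag{10}$$

*Moreover, under $\mathbb Q_{\nu,h}$,*

$$\operatorname{Var}N((0,R])=\Big(\frac2{\beta\pi^2}+o(1)\Big)\log R .$$

Formula (10) is the covariance of the Gaussian free field of the whole plane in the complex coordinate $x+ct$, tested against functions of mean zero on horizontal lines. The proof rests on the following linearization. The index $k$ refers to the line $k$, and $W_k$ is built with the weights used to pass from $k$ to $k+1$.

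**Lemma 14.** *Let $M_k(z)=c\sum_{m\ge0}W'_{k-1-m}(z+mc)$. Then $\|u_k(z)-M_k(z)\|_2=o(1/\eta)$ as $\eta\to\infty$.*

*Proof.* Put $Y=c(u+W)$ and $\rho=\delta-cS'$. Since $h-S=(1-Y)/c$, we have

$$\rho=-\partial_z\big(\log(1-Y)+Y\big),$$

with the principal logarithm. The harmonic function $q=\Im(\log(1-Y)+Y)$ satisfies

$$|q|\lesssim\min(|Y|,|Y|^2),\qquad\big|q+\tfrac12\Im(Y^2)\big|\lesssim\min(|Y|^2,|Y|^3).$$

The variables $\eta|Y(i\eta)|^2$, $\eta\ge1$, are uniformly integrable. To see this, write $\gamma_j-1$ as the sum of a bounded centered variable and a centered variable of small variance. By Lemma 6, the first gives a part of $\sqrt\eta\,W$ which is bounded in $L^4$, and the second a part which is small in $L^2$. The term $u$ is handled by Lemma 6 directly.

Since $Y\to0$ in probability, we deduce that $\|q\|_2=o(\eta^{-1/2})$, and that

$$\eta\,\mathbb E\big[\min(|Y|^2,|Y|^3)\mid\lambda\big]\longrightarrow0\quad\text{in }L^1 .$$

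This last variable is $\lesssim\eta|u|^2+\Im s$, which is bounded in $L^4$. So the convergence also holds in $L^2$. Moreover, $\mathbb E[Y^2\mid\lambda]=c^2(u^2+\sigma^2u')$ is $O(\eta^{-2})$ in $L^2$. Hence $\|\mathbb E[q\mid\lambda]\|_2=o(1/\eta)$. The gradient estimate for harmonic functions now gives

$$\|\rho\|_2=o(\eta^{-3/2}),\qquad\|\mathbb E[\rho\mid\lambda]\|_2=o(\eta^{-2}). \tag{11}$$

By Lemmas 2 and 6 and Taylor's formula,

$$u_{k+1}(z)=u_k(z+c)+cW_k'(z)+\rho_k(z)+O_{L^2}(\eta^{-3}).$$

We iterate this identity backwards in time, along the points $z+mc$, whose heights are $\eta+mv$. The term $u_{k-m}(z+mc)$ tends to zero in $L^2$. By (11), the conditional means of the terms $\rho$ sum to $o(1/\eta)$ in $L^2$. Their centered parts are orthogonal, with total variance $o(\eta^{-2})$. $\square$

*Proof of Theorem 13.* Let $\Im z,\Im w\ge\eta\ge1$. Partial fractions give

$$\sum_j\frac1{(\lambda_j-z)(\lambda_j-\bar w)}=\frac{2\pi i+u(z)-\overline{u(w)}}{z-\bar w},\qquad\sum_j\frac1{(\lambda_j-z)(\lambda_j-w)}=\frac{u(z)-u(w)}{z-w}. \tag{12}$$

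The last quotient is the average of $u'$ on the segment $[z,w]$. Differentiating and using Lemma 6, we obtain

$$\mathbb E\big[W'(z)\overline{W'(w)}\mid\lambda\big]=-\frac{4\pi i\sigma^2}{(z-\bar w)^3}+O_{L^2}(\eta^{-4}),\qquad\mathbb E\big[W'(z)W'(w)\mid\lambda\big]=O_{L^2}(\eta^{-4}).$$

For $k\ge l$, the sum of the conditional covariances of the increments of $M_k(z)$ and $\overline{M_l(w)}$ is therefore, up to $O_{L^2}(\eta^{-3})$,

$$-\int_0^\infty\frac{4\pi i\sigma^2|c|^2\,dm}{(z-\bar w+(k-l)c+2imv)^3}=-\frac{\sigma^2}{(z-\bar w+(k-l)c)^2}. \tag{13}$$

Without the complex conjugation, this sum is $O_{L^2}(\eta^{-3})$.

By Cauchy's formula and the proof of Lemma 14, the variables $\eta^3|W'|^2$ are uniformly integrable. This gives Lindeberg's condition. By the martingale central limit theorem and Lemma 14, the variables $R\,u_{\lfloor Rt\rfloor}(Rz)$ converge jointly to a Gaussian family. Their imaginary parts are the variables $X_R(t,f)$ for $f(y)=\Im\frac1{y-z}$.

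Let $\hat f(\xi)=\int f(y)e^{-i\xi y}dy$. For these test functions and $t\ge t'$, the limiting covariance given by (13) equals

$$\frac{\sigma^2}{2\pi^2}\,\Re\int_0^\infty\xi\,\overline{\hat f(\xi)}\,\hat g(\xi)\,e^{i\xi c(t-t')}\,d\xi, \tag{14}$$

which is the Fourier form of (10).

To reach $f\in C_c^\infty$, let $\Pi_\eta$ denote convolution with the Poisson kernel at height $\eta$. We have

$$f-2\Pi_\varepsilon f+\Pi_{2\varepsilon}f=-\int_0^\varepsilon\!\!\int_0^\varepsilon\Pi_{\eta+\eta'}f''\,d\eta\,d\eta' .$$

The bound $\|\Im u\|_2\lesssim1/\eta$, valid for all $\eta>0$, gives $\|X_R(t,\Pi_\eta g)\|_2\lesssim\|g\|_1/\eta$. Replacing $f$ by $2\Pi_\varepsilon f-\Pi_{2\varepsilon}f$ thus changes $X_R(t,f)$ by $O(\varepsilon)$ in $L^2$, uniformly in $R$. For fixed $\varepsilon$, the bound on $u'$ allows us to replace these convolutions by Riemann sums, again uniformly in large $R$. The expression (14) is continuous under both approximations. This proves the first claim.

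For the variance, we use the spectral measure of the point process and the identity $\xi^{-2}=4\int_0^\infty\eta e^{-2\eta|\xi|}d\eta$. The spectral measure has no atom at zero, since $\|\Im u\|_2\to0$. We get

$$\operatorname{Var}N((0,R])=\frac4{\pi^2}\int_0^\infty\eta\,\mathbb E\big[(\Im u(i\eta)-\Im u(R+i\eta))^2\big]\,d\eta .$$

For $\eta\le1$ and $x\in[0,1]$, one has $\Im s(x+i\eta)\lesssim\Im s(i)/\eta$, and $\int_0^1\Im s(x+i\eta)\,dx\lesssim\Im s(i)$. Hence $\mathbb E[(\Im s(i\eta))^2]\lesssim1/\eta$, and the range $\eta\le1$ contributes $O(1)$.

For $\eta\ge R$, the expectation is $O(R^2\eta^{-4})$ by Lemma 6, so this range also contributes $O(1)$.

For $1\le\eta\le R$, Lemma 14 and (13) show that the expectation is $\sigma^2/(4\eta^2)+o(\eta^{-2})+O(R^{-2})$, where the term $o(\eta^{-2})$ is uniform in $R$. The total is $(\sigma^2/\pi^2+o(1))\log R$. $\square$

## 8. A characterization of the $\operatorname{Sine}_\beta$ process

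**Theorem 15.** *Suppose that $\nu$ has moments of all orders and that $\sigma>0$. The following are equivalent.*

1. *Some law in $\mathcal P$ is invariant for two different values of $h$.*
2. *For some $h$ and some $\beta'>0$, the process $\operatorname{Sine}_{\beta'}$ of density one is invariant.*
3. *The law $\nu$ is a gamma law.*

*In this case, $\operatorname{Sine}_\beta$ with $\beta=2/\sigma^2$ is the only invariant law in $\mathcal P$, for every $h$.*

By Theorem 13, the leading order of the fluctuations depends only on $\sigma$. We show that the first cumulant at which two laws of weights differ can be read in a lower order term, with a coefficient which depends on $h$.

**Proposition 16.** *Let $n\ge3$. Let $\nu$ and $\tilde\nu$ have all moments, and the same cumulants $\kappa_l$ for $l<n$. Let $\theta$ be the difference of their $n$-th cumulants. For a function $\mathfrak m$ of $u$ and its derivatives at $i\eta$, let $D_{\mathfrak m}(\eta)$ be the difference of its expectations under $\mathbb Q_{\nu,h}$ and $\mathbb Q_{\tilde\nu,h}$. Then, as $\eta\to\infty$,*

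$$\eta^{2n-2}D_{u^{n-1}\bar u}(\eta)\longrightarrow\theta A_n\,c^{n-2},$$

*and, if $n\ge4$,*

$$\eta^{2n-3}D_{u^{n-2}\bar u}(\eta)\longrightarrow\theta\big(B_n\,c^{n-2}+B_n'\,c^{n-3}\bar c\big).$$

*The constants $A_n$, $B_n$ and $B'_n$ are nonzero and depend only on $n$.*

*Proof.* A *monomial* is a product of factors $u^{(r)}(z)$ and $\overline{u^{(r)}(z)}$, at $z=i\eta$. Its *degree* is the number of factors. We give the *order* $r+1$ to $u^{(r)}$, the order $r+\frac12$ to $W^{(r)}$ and the order $1$ to $1/\eta$. Conjugates have the same order, and orders add in products. By Lemma 6, the Marcinkiewicz–Zygmund inequality and Cauchy's formula, a product of order $\omega$ is $O(\eta^{-\omega})$ in every $L^p$.

*Expansion of one step.* Write $u^+(z)=u(z+c)+\vartheta(z)$. We have the asymptotic expansion

$$\vartheta\sim cW'+\sum_{l\ge1}c^{l+1}(u+W)^l(u'+W')-\sum_{l\ge2}\frac{c^l}{l!}u^{(l)} . \tag{15}$$

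It can be truncated with an error smaller than any given power of $1/\eta$ in every $L^p$. Indeed, with $Y=c(u+W)$, one has $\delta=cS'(1+\dots+Y^{M-1})+\delta Y^M$ and $|\delta|\le1/\eta$. By Cauchy's formula, the expansion can be differentiated.

Let $\mathfrak m$ be a nonconstant monomial of order $\omega$, and let $F_{\mathfrak m}(\eta)$ be its expectation in equilibrium. By invariance, $F_{\mathfrak m}(\eta)-F_{\mathfrak m}(\eta+v)$ is the sum of the expectations of the products obtained as follows. A nonempty set of factors of $\mathfrak m$ is replaced by the corresponding derivatives of $\vartheta$ or $\bar\vartheta$, and the other factors are evaluated at $z+c$. We expand the replaced factors by (15) and the others by Taylor's formula at $z$. We then take the conditional expectation given $\lambda$.

The conditional expectation of a product of factors $W^{(r)}$ and $\overline{W^{(r)}}$ is a sum over the partitions of these factors into blocks of size at least two. A block of size $l$ contributes a constant times

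$$\kappa_l\sum_j(\lambda_j-z)^{-A}(\lambda_j-\bar z)^{-B},$$

where $A+B$ equals $l$ plus the number of derivatives in the block. If $AB=0$, this sum is a multiple of a derivative of $u$ or $\bar u$, of order $A+B$. If $A,B\ge1$, differentiating (12) shows that it is the *main term*

$$J(A,B)=\int_{\mathbb R}(y-z)^{-A}(y-\bar z)^{-B}\,dy,$$

plus terms of order $A+B$ which are linear in $u$, $\bar u$ and their derivatives. By the residue theorem, $J(A,B)$ is a nonzero constant times $\eta^{1-A-B}$.

Each resulting term is thus a constant times $\eta^{-m}\mathfrak m'$, where $\mathfrak m'$ is a monomial. Write its order as $\omega+e$, and call $e$ its *excess*. The excess is the sum of the following contributions:

- $1$ for each factor $u$ or $u'$ taken from the middle sum of (15);
- $l-1$ for each block of size $l$ giving its main term, and $l$ for each other block of size $l$;
- at least $2$ for each term from the last sum of (15), and at least $1$ for each Taylor correction to a factor which is not replaced.

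It follows that $e\ge1$. If $e=1$, exactly two factors are replaced, by derivatives of $cW'$ and of its conjugate. In that case $\mathfrak m'$ is the product of the remaining factors, and its degree is smaller by two.

Cumulants $\kappa_l$ with $l\ge n$ appear only when $e\ge n-1$. When $e=n-1$, they appear only through a single block of size $n$ giving its main term, with no other contribution to the excess. We call these the *source terms*.

Subtracting the expansions for $\nu$ and $\tilde\nu$, we get

$$D_{\mathfrak m}(\eta)-D_{\mathfrak m}(\eta+v)=\sum C\,\eta^{-m}D_{\mathfrak m'}(\eta)+\theta\,\mathcal S_{\mathfrak m}(\eta)+O(\eta^{-\omega-n}). \tag{16}$$

The finite sum runs over the terms with $1\le e\le n-1$. The quantity $\mathcal S_{\mathfrak m}=O(\eta^{-\omega-n+1})$ is the expectation under $\mathbb Q_{\nu,h}$ of the coefficient of $\kappa_n$ in the source terms.

*An a priori bound.* We claim that, for every monomial of order $\omega$,

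$$D_{\mathfrak m}(\eta)=O(\eta^{-\omega-j}),\qquad0\le j\le n-2. \tag{17}$$

For $j=0$, this is Lemma 6. We argue by induction on $j$ and, for fixed $j$, on the degree, starting from $D_1=0$.

In (16), the terms with $e=1$ are $O(\eta^{-\omega-j-1})$ by the induction on the degree. Those with $e\ge2$ satisfy the same bound by the induction on $j$. So does the source, since $j\le n-2$. Summing (16) along $\eta,\eta+v,\eta+2v,\dots$ gives (17).

*The two monomials.* For $l\ge1$, the function $\mathbb E[u(z)^l]$ is holomorphic, independent of $x$, and tends to zero at infinity. It therefore vanishes.

Take $\mathfrak m=u^{n-1}\bar u$, or $\mathfrak m=u^{n-2}\bar u$ with $n\ge4$. The terms with $e=1$ in (16) vanish, because $\mathfrak m'$ is a positive power of $u$. By (17), the terms with $e\ge2$ are $O(\eta^{-\omega-n})$.

In a source term, the factor $\bar u$ must be replaced, since a main term requires $B\ge1$. All the other factors must then be replaced too, since otherwise a positive power of $u$ remains.

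For $u^{n-1}\bar u$, each of the $n$ factors is replaced by $cW'$ or its conjugate. For $u^{n-2}\bar u$, exactly one factor is replaced instead by $c^2WW'$ or its conjugate. Hence

$$\mathcal S_{u^{n-1}\bar u}=c^{n-1}\bar c\,J(2n-2,2),$$

$$\mathcal S_{u^{n-2}\bar u}=(n-2)\,c^{n-1}\bar c\,J(2n-3,2)+c^{n-2}\bar c^{\,2}J(2n-4,3).$$

To leading order, summing along $\eta,\eta+v,\dots$ amounts to integrating from $\eta$ to infinity and dividing by $v=\pi c\bar c$. This gives both limits. $\square$

*Proof of Theorem 15.* By Remark 11, property 3 implies properties 1 and 2, as well as the last assertion.

Suppose now that $\nu$ is not a gamma law. Let $\tilde\nu$ be the gamma law with the same mean and variance, so that $\mathbb Q_{\tilde\nu,h}$ is the law of $\operatorname{Sine}_\beta$ for every $h$. A gamma law is determined by its moments. Hence there is a first $n\ge3$ at which the cumulants of $\nu$ and $\tilde\nu$ differ, and Proposition 16 applies with $\theta\ne0$.

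The first limit shows that $\mathbb Q_{\nu,h}$ is not the law of $\operatorname{Sine}_\beta$. By the variance formula of Theorem 13, it is not the law of $\operatorname{Sine}_{\beta'}$ for $\beta'\ne\beta$ either. Thus property 2 fails.

Finally, suppose that $\mathbb Q_{\nu,h_1}=\mathbb Q_{\nu,h_2}$, and let $c_1,c_2$ be the corresponding values of $c$. The functions $D_{\mathfrak m}$ are the same at both levels, so $c_1^{n-2}=c_2^{n-2}$. If $n=3$, this gives $c_1=c_2$.

If $n\ge4$, the second limit gives in addition $\bar c_1/c_1=\bar c_2/c_2$. The ratio $c_1/c_2$ is then real and of modulus one. Since $c_1$ and $c_2$ both lie in $\mathbb H$, they are equal.

In all cases $h_1=h_2$, so property 1 fails. $\square$

## References

[A] T. Assiotis, Uniqueness for DLR equations of $\operatorname{Sine}_\beta$, arXiv:2609.06832.

[AS] T. Assiotis and K. Suzuki, Sine beta is tail trivial, arXiv:2610.10849.

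[AW] M. Aizenman and S. Warzel, On the ubiquity of the Cauchy distribution in spectral problems, *Probab. Theory Related Fields* 163 (2015).

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau and J. Yin, Fixed energy universality for generalized Wigner matrices, *Comm. Pure Appl. Math.* 69 (2016).

[BG] A. Borodin and V. Gorin, General $\beta$-Jacobi corners process and the Gaussian free field, *Comm. Pure Appl. Math.* 68 (2015).

[BH] P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

[BMP] P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, *Comm. Math. Phys.* 390 (2022).

[Bou] C. Boutillier, The bead model and limit behaviors of dimer models, *Ann. Probab.* 37 (2009).

[C] M. Cotlar, A unified theory of Hilbert transforms and ergodic theorems, *Rev. Mat. Cuyana* 1 (1955).

[DM] L. Dumaz and M. Malvy, Long-range correlation of the $\operatorname{Sine}_\beta$ point process, arXiv:2603.15289.

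[EHL] M. Erbar, M. Huesmann and T. Leblé, The one-dimensional log-gas free energy has a unique minimizer, *Comm. Pure Appl. Math.* 74 (2021).

[FS] T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model, *Comm. Math. Phys.* 185 (1997).

[GH] V. Gorin and J. Huang, Dynamical loop equation, *Ann. Probab.* 52 (2024).

[GN] A. Galligo and J. Najnudel, Dynamics of roots of randomized derivative polynomials, arXiv:2503.06650.

[H] J. Huang, Eigenvalues for the minors of Wigner matrices, *Ann. Inst. Henri Poincaré Probab. Stat.* 58 (2022).

[HL] J. Huang and B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, *Probab. Theory Related Fields* 175 (2019).

[KN] R. Killip and I. Nenciu, Matrix models for circular ensembles, *Int. Math. Res. Not.* (2004).

[L] T. Leblé, CLT for fluctuations of linear statistics in the Sine-beta process, *Int. Math. Res. Not.* (2021).

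[MP] J. Mairesse and B. Prabhakar, The existence of fixed points for the $\cdot/GI/1$ queue, *Ann. Probab.* 31 (2003).

[NN] J. Najnudel and A. Nikeghbali, Cauchy laws for zeta logarithmic derivatives and stationary Stieltjes transforms, arXiv:2609.15862.

[NV] J. Najnudel and B. Virág, The bead process for beta ensembles, arXiv:1904.00848.

[Or] D. Ornstein, *Ergodic Theory, Randomness, and Dynamical Systems*, Yale University Press, 1974.

[Os] S. Osada, Isomorphisms between determinantal point processes with translation-invariant kernels and Poisson point processes, *Ergodic Theory Dynam. Systems* 41 (2021).

[PS] R. Pemantle and S. Subramanian, Zeros of a random analytic function approach perfect spacing under repeated differentiation, arXiv:1409.7956.
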